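\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The valence of harmonic polynomials is linear in the larger degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Given polynomials $p,q$ of degrees $n>m$, we prove that $p-\overline q$ has at most $(2m+1)n+C_m n^{3/4}\log n$ zeros. Thus the maximal valence grows linearly in $n$ for every fixed $m$, and the bound conjectured by Lee, Lerario and Lundberg holds asymptotically.
\end{abstract}
\maketitle

\section{Introduction}

Let $p,q$ be complex polynomials with $\deg p=n>m=\deg q\ge1$, and consider the harmonic mapping of the plane
\begin{equation}\label{F}
F=p-\overline q,\qquad \det DF=|p'|^2-|q'|^2 .
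\end{equation}
We write $Z(F)$ for the number of distinct zeros of $F$, and $Z(n,m)$ for the largest value of $Z(F)$ with these degrees. Since a constant may be added to $p$, this is also the largest number of times that such a mapping can take a value. Our question is the following.

\emph{When $m$ is fixed, how fast can $Z(n,m)$ grow with $n$?}

The basic result is due to Wilmshurst \cite{W}, who answered a question of Sheil-Small by proving that
\begin{equation}\label{wil}
Z(n,m)\le n^2 ,
\end{equation}
with equality for $m=n-1$. He conjectured the bound $3n-2+m(m-1)$, which is linear in $n$. For $m=1$ this was proved by Khavinson and \'Swi\c atek \cite{KS}, and shown to be sharp by Geyer \cite{G}. Lee, Lerario and Lundberg \cite{LLL} found counterexamples with $m=n-3$, and proposed instead
\begin{equation}\label{conj}
Z(n,m)\le 2m(n-1)+n .
\end{equation}
Further lower bounds are given in \cite{HLLM,KLS,L}. In particular, Lundberg \cite{L} proved that $Z(n,m)\ge n\sqrt m$. As for upper bounds, to our knowledge there is no $m\ge2$ for which linear growth, or even $Z(n,m)=o(n^2)$, was known.

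We prove linear growth for all $m$, with the slope predicted by \eqref{conj}.

\begin{theorem}\label{main}
For every $m\ge1$ there is a constant $C_m$ such that, for all $n>m$,
\begin{equation}\label{bound}
Z(n,m)\le 2m(n-1)+n+C_m\,n^{3/4}\log n .
\end{equation}
\end{theorem}

We do not remove the last term, so \eqref{conj} is obtained only asymptotically.

Our argument has some resemblance to the scheme by which Alessandrini and Nesi \cite[Section 2]{AN} prove that a $\sigma$--harmonic mapping is invertible. They convert a winding number on the boundary into a number of critical points, and when this number is zero they conclude by monodromy. Here critical points are present, and we measure the failure of invertibility. A winding number reduces the problem to the zeros where $\det DF<0$. From each of these we continue a local inverse of $p$ until it meets an obstruction. The relation between the number of sheets and the number of critical points then shows that few of these continuations can be highly branched.

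The idea of viewing such zeros as attracting fixed points, and of charging them to the critical points of $p$ as in Fatou's theorem, belongs to Khavinson and \'Swi\c atek \cite{KS}. It applies directly only for $m=1$. For $m\ge2$ the mapping $q^{-1}\circ\overline p$ is multivalued, and its basins of attraction may overlap. The new ingredients are a stopping rule which keeps the basins apart, and a proof that the rule intervenes for only $o(n)$ of them.

Section \ref{S2} proves Theorem \ref{main} for generic mappings, and Section \ref{S3} removes this restriction. In Section \ref{S4} we show that $Z(n,m)\ge(m+1)n$, so that the leading term of \eqref{bound} is correct within a factor of two.

\section{A generic case}\label{S2}

In this section $m\ge2$. The symbols $C_m,c_m$ denote positive constants which depend only on $m$ and may change from line to line. We write $B_r(z)$ for the open disk with center $z$ and radius $r$, and $B_r=B_r(0)$, $B=B_1$. Let $V$ be the set of critical values of $q$, and put
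\[
\delta(W)={\rm dist}(W,V).
\]

\begin{definition}\label{generic}
The mapping $F$ is \emph{generic} if
\begin{itemize}
\item[(i)] $\det DF\ne0$ and $p'\neq0$ at every zero of $F$;
\item[(ii)] there are no points $z,w$ with $q(z)\in V$, $q(w)=\overline{p(z)}$ and $q(z)=\overline{p(w)}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{generic.th}
If $F$ is generic, then $Z(F)\le 2m(n-1)+n+C_mn^{3/4}\log n$.
\end{theorem}

Until the end of the section $F$ is generic, and $\mathcal N$ denotes the set of its zeros at which $\det DF<0$.

\begin{proposition}\label{winding}
We have $Z(F)=n+2\,\#\mathcal N$.
\end{proposition}
\begin{proof}
Since $n>m$, the winding number of $F$ along a large circle is $n$. It equals the sum of the signs of $\det DF$ at the zeros, which is $Z(F)-2\,\#\mathcal N$.
\end{proof}

We fix a number $\varepsilon\in(1/4,1/2)$. It will be specified, in terms of $p$ and $q$ alone, just before Proposition \ref{second}. The next lemma is a stopped version of the classical continuation of the Koenigs map, see \cite[Section 8]{M}.

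\begin{lemma}\label{koenigs}
For every $a\in\mathcal N$ there are $\lambda=\lambda_a\in(0,1)$ and a function $\psi=\psi_a$, holomorphic in $B$ and continuous in $\overline B$, with $\psi(0)=a$, $\psi'(0)\ne0$, and with the following properties. For $\zeta\in\overline B$ put
\[
z_0=\psi(\zeta),\quad z_1=\psi(\lambda\overline\zeta),\quad z_2=\psi(\lambda^2\zeta),\quad z_3=\psi(\lambda^3\overline\zeta),\ \dots
\]
Then $q(z_0)\notin V$ and
\begin{gather}
q(z_1)=\overline{p(z_0)},\label{step}\\
|q(z_2)-q(z_0)|\le\varepsilon\,\delta(q(z_0)).\label{rule}
\end{gather}
Moreover, there is $\zeta_a\in\partial B$ at which either $p'(z_0)=0$ or equality holds in \eqref{rule}.
\end{lemma}
\begin{proof}
Let $f=q^{-1}\circ\overline p$ be the antiholomorphic germ which fixes $a$, and let $\lambda=|p'(a)/q'(a)|\in(0,1)$. By the theorem of Koenigs, $f\circ f$ becomes $\zeta\mapsto\lambda^2\zeta$ in a suitable holomorphic coordinate. In this coordinate $f$ commutes with $\zeta\mapsto\lambda^2\zeta$, so its power series in $\overline\zeta$ has only a linear term. After a rotation, $f$ is $\zeta\mapsto\lambda\overline\zeta$. This gives $\psi$, satisfying \eqref{step}, near $0$. Condition (ii) with $z=w=a$ gives $q(a)\notin V$, so \eqref{rule} holds strictly near $0$.

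Let $R$ be the supremum of the radii $r$ such that $\psi$ is holomorphic in $B_r$ and satisfies \eqref{rule} strictly there. Equation \eqref{step} persists in $B_R$. If $R=\infty$, then \eqref{step} and $n>m$ bound $\max_{|\zeta|=r}|\psi|$ independently of $r$, which is impossible for a nonconstant entire function. So $R<\infty$, and we rescale to $R=1$.

We can write \eqref{step} as $p\circ\psi=h$, where
\begin{equation}\label{h}
h(\zeta)=h_a(\zeta)=\overline{q(\psi(\lambda\overline\zeta))}
\end{equation}
is holomorphic in the larger disk $B_{1/\lambda}$. Hence $\psi$ is bounded, and its cluster set at each point of $\partial B$ is finite as well as connected. Thus $\psi$ is continuous in $\overline B$, where \eqref{step} and \eqref{rule} hold. If $q(z_0)\in V$, then \eqref{rule} gives $q(z_0)=q(z_2)=\overline{p(z_1)}$, contrary to (ii).

Finally, suppose that $p'(z_0)\neq0$ and that \eqref{rule} is strict everywhere on $\partial B$. Then the local inverses of $p$ continue $\psi$ to a larger disk, in which \eqref{rule} is still strict. This contradicts the definition of $R$.
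\end{proof}

We choose one point $\zeta_a$ for each $a$. We say that $a$ is of the \emph{first kind} if $p'(\psi_a(\zeta_a))=0$, and of the \emph{second kind} otherwise. The purpose of \eqref{rule} is the following separation property.

\begin{proposition}\label{sep}
The mapping $(a,\zeta)\mapsto(z_0,z_1)$ is one--to--one on $\mathcal N\times\overline B$. Consequently:
\begin{itemize}
\item[(a)] at most $m(n-1)$ zeros are of the first kind;
\item[(b)] for every $W\in\mathbb C$, at most $m^2$ pairs $(a,\zeta)\in\mathcal N\times\overline B$ satisfy $q(\psi_a(\zeta))=W$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $g$ be the branch of $q^{-1}$ in the disk with center $q(z_0)$ and radius $\delta(q(z_0))$ which takes the center to $z_0$. By \eqref{rule}, $q(z_2)$ lies in this disk. As functions of $\zeta\in\overline B$, both $z_2$ and $g(q(z_2))$ are continuous lifts of $q(z_2)$ through the covering $q:\mathbb C\setminus q^{-1}(V)\to\mathbb C\setminus V$. They agree at $\zeta=0$. Hence
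\begin{equation}\label{det}
z_2=g(q(z_2))=g\big(\overline{p(z_1)}\big),
\end{equation}
and the right-hand side depends on $(z_0,z_1)$ only.

By induction, $(z_0,z_1)$ determines the whole sequence $z_k$. It therefore determines the limit $a$. It also determines $\zeta$, because $z_{2k}=\psi_a(\lambda^{2k}\zeta)$ and $\psi_a$ is one--to--one near $0$.

By \eqref{step}, each $z_0$ allows at most $m$ values of $z_1$. There are at most $n-1$ possible values of $z_0$ in (a), and at most $m$ in (b).
\end{proof}

It remains to count the zeros of the second kind. To do so we continue $\psi_a$, as a branch of $p^{-1}\circ h_a$, along all paths in $B_{1/\lambda_a}$. Let $X_a$ be the Riemann surface of the resulting multivalued function. It is a connected branched covering of $B_{1/\lambda_a}$, with a finite number $d_a$ of sheets. It carries holomorphic functions $\zeta$ and $z$ such that $p(z)=h_a(\zeta)$. By \eqref{h} and Proposition \ref{sep}(b),
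\begin{equation}\label{hval}
\#\{(a,\zeta):\ a\in\mathcal N,\ \zeta\in B_{1/\lambda_a},\ h_a(\zeta)=W\}\le m^2\quad\text{for every }W .
\end{equation}
In particular, on the disjoint union of all the $X_a$, the function $z$ takes almost every value at most $m^2$ times.

\begin{proposition}\label{sheets}
We have $\sum_{a\in\mathcal N}(d_a-1)\le m^2(n-1)$.
\end{proposition}
\begin{proof}
By the Riemann--Hurwitz formula, the total branching order of $X_a$ is at least $d_a-1$. Branching occurs only where $p'(z)=0$. If $z^*$ is a zero of $p'$ of multiplicity $k$, and $h_a(\zeta)=p(z^*)$, then at most $k+1$ sheets over $\zeta$ meet at the value $z^*$. They contribute at most $k$ to the branching order. We now sum over the zeros of $p'$ and use \eqref{hval}.
\end{proof}

So most of the surfaces $X_a$ have few sheets. We shall see that those of the second kind then cover a large area. The tool is a form of Ahlfors' length--area principle, see \cite[Chapter 2]{H}.

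\begin{lemma}\label{area}
Let $\tau:X\to B$ be a branched covering with $d$ sheets, where $X$ is connected, and let $\chi$ be holomorphic on $X$. Suppose that a path in $\{|\tau|\le1/2\}$ joins a point where $\chi=z^*$ to a point where $|\chi-z^*|\ge r>0$. Then the area of $\chi(X)\cap B_r(z^*)$, counted with multiplicity, is at least $r^2/(16\pi d)$.
\end{lemma}
\begin{proof}
For $0<s<r$ let $\Gamma_s=\{|\chi-z^*|=s\}$ and $\ell(s)=\int_{\Gamma_s}|d\chi|$. The area in question is $\int_0^r\ell(s)\,ds$. For almost every $s$, the set $\Gamma_s$ is a smooth curve, and one of its components meets the given path.

If this component is closed, then $\ell(s)\ge2\pi s$. Otherwise it leaves every compact subset of $X$, and the Schwarz inequality gives
\[
\frac14\le\Big(\int_{\Gamma_s}|d\tau|\Big)^2\le\ell(s)\int_{\Gamma_s}\Big|\frac{d\tau}{d\chi}\Big|^2|d\chi| .
\]
By the coarea formula, the last integral, integrated in $s$, is at most $\pi d$. Hence $\int ds/\ell(s)\le4\pi d$ over the values of $s$ of this second type.

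One of the two types occupies a set of measure at least $r/2$. In the first case $\int\ell\ge\pi r^2/4$. In the second case, again by the Schwarz inequality, $\int\ell\ge(r/2)^2/(4\pi d)$.
\end{proof}

The area obtained in this way will be comparable to the square of the distance from $q^{-1}(V)$. We must therefore bound the number of scales at which this distance can occur. We use the familiar fact, underlying Newton's polygon, that a polynomial is close to a monomial at the scales which are far from its roots.

Let $P(x)=A\prod_i(x-r_i)$ be a nonconstant polynomial, with $|r_1|\le|r_2|\le\dots$. For $t\in\mathbb R$ and $0\le j\le\deg P$ we put
\[
j_P(t)=\#\{i:|r_i|<e^t\},\qquad
\omega_P(t)=\sum_{r_i\ne0}e^{-|t-\log|r_i||},\qquad
A_j(P)=A\prod_{i>j}(-r_i).
\]
We also put $\mathcal A_t=\{x:|\log|x|-t|\le1\}$ and
\[
\eta=\frac{1}{400\,m^{10}} .
\]

\begin{lemma}\label{poly}
Write $j=j_P(t)$ and $\omega=\omega_P(t)$.
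\begin{itemize}
\item[(a)] If $\omega\le\eta$, then $P(x)=A_j(P)\,x^je^{\theta(x)}$ in $\mathcal A_t$, where $\theta$ is holomorphic and $|\theta|\le6\eta$.
\item[(b)] Suppose that $P$ is at most $\mu$--to--one on a measurable set $E\subset\mathcal A_t$ of area at least $\kappa e^{2t}$. Then $j\le C(\omega+\mu)/\kappa$, where $C$ is an absolute constant.
\item[(c)] For $M\ge1$, the numbers $t$ which satisfy
\[
\omega_P(t)>\eta,\qquad j_P(t)\le M(1+\omega_P(t))
\]
have at most $C_mM\log(1+\deg P)$ distinct integer parts.
\end{itemize}
\end{lemma}
\begin{proof}
In (a) and (b) we rescale to $t=0$ and write
\begin{equation}\label{fact}
P(x)=A_j(P)\,x^j\prod_{i\le j}\Big(1-\frac{r_i}x\Big)\prod_{i>j}\Big(1-\frac x{r_i}\Big).
\end{equation}
In $\mathcal A_0$ the moduli of the fractions have sum at most $e\,\omega$. Since $|\log(1-\xi)|\le2|\xi|$ for $|\xi|\le1/2$, part (a) follows.

For (b), we estimate each factor of \eqref{fact} separately. The singularities $\log|x-r_i|$ and $1/|x-r_i|$ are locally integrable, so there is an absolute constant $C_0$ such that
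\[
\int_{\mathcal A_0}\left(\left|\log\Big|\frac{P(x)}{A_j(P)x^j}\Big|\right|+\Big|\frac{xP'(x)}{P(x)}-j\Big|\right)dx_1dx_2\le C_0\,\omega .
\]
We may assume that $j\ge1$ and $j\ge4C_0\omega/\kappa$. Then the integrand is at most $j/2$ on a subset $E'$ of $E$ of area at least $\kappa/2$. On $E'$ we have $|P'/P|\ge j/6$, while $\log|P|$ ranges in an interval of length $3j$. By the change of variables $W=P(x)$,
\[
\frac\kappa2\cdot\frac{j^2}{36}\le\int_{E'}\Big|\frac{P'}P\Big|^2\le\mu\cdot2\pi\cdot3j ,
\]
which proves (b).

For (c), consider the nondecreasing function $\nu(t)=\sum_ie^t/(e^t+|r_i|)$. It satisfies
\[
0\le\nu\le\deg P,\qquad \nu\le j_P+\omega_P,\qquad \nu'\ge\omega_P/4 .
\]
Also, $\omega_P\ge\omega_P(t)/e$ on $[t,t+1]$. For $t$ as in (c) we have $1+\nu(t)\le C_mM\omega_P(t)$, and therefore
\[
1+\nu(t+1)\ge(1+c_m/M)(1+\nu(t)).
\]
Hence a set of such numbers with mutual distances at least $1$ has at most $C_mM\log(1+\deg P)$ elements, and (c) follows.
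\end{proof}

We can now choose $\varepsilon$. By a \emph{chain} we mean a triple $(v,c,b)$ with
\[
v\in V,\qquad q(c)=v,\qquad q(b)=\overline{p(c)} .
\]
There are at most $m^3$ chains. To each of them we attach the polynomials
\begin{align*}
P_1(x)&=p(c+x)-p(c),& Q_1(x)&=q(c+x)-v,\\
P_2(y)&=p(b+y)-\overline v,& Q_2(y)&=q(b+y)-q(b).
\end{align*}
Note that $P_1,Q_1,Q_2$ vanish at $0$. Given integers $j_1,k_1,k_2\ge1$ and $j_2\ge0$ for which the four coefficients below are defined and nonzero, we put
\begin{equation}\label{Lambda}
N=j_1j_2-k_1k_2,\qquad
\Lambda=\left(\frac{A_{j_1}(P_1)}{\overline{A_{k_2}(Q_2)}}\right)^{j_2}
\left(\frac{\overline{A_{j_2}(P_2)}}{A_{k_1}(Q_1)}\right)^{k_2}.
\end{equation}
If $N=0$, then $j_1,j_2\le m^2$, and there are at most $m^4$ such quadruples. Let $\mathcal G$ be the set of all $k_2$--th roots of $\Lambda$, taken over all chains and all quadruples with $N=0$. Then $\#\mathcal G\le m^8$. Since $90\,m^{10}\eta<1/4$, we can fix $\varepsilon\in(1/4,1/2)$ such that
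\begin{equation}\label{eps}
\big|\varepsilon-|\gamma-1|\big|>45\,m^2\eta\qquad\text{for every }\gamma\in\mathcal G .
\end{equation}

\begin{proposition}\label{second}
For every $L\ge1$, at most $C_mL^3\log n$ zeros of the second kind satisfy $d_a\le L$.
\end{proposition}
\begin{proof}
Let $a$ be such a zero, and let $z_0,z_1,z_2$ be the points associated with $\zeta=\zeta_a$. We choose successively
\begin{itemize}
\item a point $v\in V$ nearest to $q(z_0)$,
\item a root $c$ of $q-v$ nearest to $z_0$,
\item a root $b$ of $q-\overline{p(c)}$ nearest to $z_1$.
\end{itemize}
This defines a chain. Put $x=z_0-c\ne0$, $y=z_1-b$ and $s=\log|x|$. By \eqref{step}, and because equality holds in \eqref{rule},
\begin{equation}\label{two}
Q_2(y)=\overline{P_1(x)},\qquad \overline{P_2(y)}=(1+u)\,Q_1(x)\quad\text{with }|u|=\varepsilon .
\end{equation}
We shall prove that, for each chain, the integer part $\lfloor s\rfloor$ takes at most $C_mL^2\log n$ values, and that each value arises from at most $C_mL$ zeros. This gives the proposition. We begin with the second assertion.

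\smallskip
\emph{Step 1: the area covered near $z_0$.} We apply Koebe's growth theorem to the univalent function $g$ in \eqref{det}, and use $|q'(z_0)/(q(z_0)-v)|\le m/|x|$. We obtain
\[
|z_2-z_0|\ge\frac{\varepsilon}{(1+\varepsilon)^2}\,\frac{|q(z_0)-v|}{|q'(z_0)|}\ge\frac{|x|}{7m}.
\]
Let $I$ be the segment from $\zeta_a$ to $\lambda^2\zeta_a$. Its length in the pseudohyperbolic distance of $B_{1/\lambda}$ is
\[
\frac{\lambda-\lambda^3}{1-\lambda^4}=\frac\lambda{1+\lambda^2}\le\frac12 .
\]
So a M\"obius transformation of $B_{1/\lambda}$ onto $B$ takes $I$ into $\overline{B_{1/2}}$. The function $\psi$ lifts $I$ to a path in $X_a$ along which $z$ goes from $z_0$ to $z_2$. By Lemma \ref{area} and \eqref{hval}, the set
\[
E_a=z(X_a)\cap B_{|x|/(7m)}(z_0)
\]
has area at least $c_m|x|^2/L$.

Almost every point belongs to at most $m^2$ of the sets $E_a$, and $E_a-c\subset\mathcal A_s$. Comparing areas, we see that at most $C_mL$ of our zeros have given $c$ and $\lfloor s\rfloor$.

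Moreover, by \eqref{hval} and $d_a\le L$, the polynomial $p$ is at most $m^2L$--to--one on $E_a$. Lemma \ref{poly}(b) yields
\begin{equation}\label{j1}
j_{P_1}(s)\le C_mL^2(1+\omega_{P_1}(s)).
\end{equation}
By Lemma \ref{poly}(c), the zeros for which $\omega_{P_1}(s)>\eta$ give at most $C_mL^2\log n$ values of $\lfloor s\rfloor$. Those for which $\omega_{Q_1}(s)>\eta$ give at most $C_m$ values, because $j_{Q_1}\le m$. From now on we may therefore assume that
\begin{equation}\label{tame1}
\omega_{P_1}(s)\le\eta,\qquad\omega_{Q_1}(s)\le\eta .
\end{equation}
Put $j_1=j_{P_1}(s)$, so that $1\le j_1\le C_mL^2$. Since $P_1(x)\ne0$, we have $y\ne0$, and we put $t=\log|y|$.

\smallskip
\emph{Step 2: the area covered near $z_1$.} Let $\zeta$ move along $I$, starting from $\zeta_a$, until $|\psi(\zeta)-z_0|$ first equals $|x|/(7m)$. A continuous determination of $\log(\psi(\zeta)-c)$ changes by at least $1/(8m)$ in modulus. By Lemma \ref{poly}(a), the logarithm of
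\[
P_1(\psi(\zeta)-c)=\overline{Q_2(\psi(\lambda\overline\zeta)-b)}
\]
changes by at least $1/(8m)-12\eta\ge1/(9m)$ in modulus.

By the choice of $b$, all roots of $Q_2$ are at distance at least $|y|$ from $y$. Hence $|Q_2'/Q_2|\le2m/|y|$ in $B_{|y|/2}(y)$. It follows that $\psi(\lambda\overline\zeta)$ must leave the disk $B_{|y|/(30m^2)}(z_1)$, since otherwise the change would be at most $1/(15m)$.

We apply Lemma \ref{area}, with $d=1$, to the holomorphic function $\overline{\psi(\lambda\overline\zeta)}$ on $B_{1/\lambda}$. By Proposition \ref{sep}(b), this function is at most $m^2$--to--one. So the set $\psi(B)\cap B_{|y|/(30m^2)}(z_1)$ has area at least $c_m|y|^2$. By \eqref{hval}, $p$ is at most $m^2$--to--one on $\psi(B)$. Lemma \ref{poly}(b) now yields
\begin{equation}\label{j2}
j_{P_2}(t)\le C_m(1+\omega_{P_2}(t)).
\end{equation}

Consider the zeros for which $\omega_{P_2}(t)>\eta$ or $\omega_{Q_2}(t)>\eta$. By \eqref{j2} and Lemma \ref{poly}(c), they give at most $C_m\log n$ values of $\lfloor t\rfloor$. Every root $r$ of $Q_2$ satisfies $|y-r|\ge|y|$, and therefore
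\[
\tfrac12\max(|y|,|r|)\le|y-r|\le2\max(|y|,|r|).
\]
Thus $\lfloor t\rfloor$ determines $|Q_2(y)|$ up to a factor $C_m$. On the other hand, by \eqref{two} and Lemma \ref{poly}(a),
\[
\big|\log|Q_2(y)|-\log|A_{j_1}(P_1)|-j_1s\big|\le6\eta .
\]
Hence each pair $(\lfloor t\rfloor,j_1)$ allows at most $C_m$ values of $\lfloor s\rfloor$. These zeros, too, give at most $C_mL^2\log n$ values of $\lfloor s\rfloor$.

\smallskip
\emph{Step 3: the remaining scales.} We are left with the zeros which satisfy \eqref{tame1} and also $\omega_{P_2}(t)\le\eta$, $\omega_{Q_2}(t)\le\eta$. Put
\[
k_1=j_{Q_1}(s),\qquad j_2=j_{P_2}(t),\qquad k_2=j_{Q_2}(t).
\]
We have $1\le k_1,k_2\le m$, and $j_2\le C_m$ by \eqref{j2}. So there are at most $C_mL^2$ possible quadruples $(j_1,k_1,j_2,k_2)$. By Lemma \ref{poly}(a), equations \eqref{two} become
\[
\overline y^{\,k_2}=\frac{A_{j_1}(P_1)}{\overline{A_{k_2}(Q_2)}}\,x^{j_1}e^{\theta_1},\qquad
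\overline y^{\,j_2}=(1+u)\,\frac{A_{k_1}(Q_1)}{\overline{A_{j_2}(P_2)}}\,x^{k_1}e^{\theta_2},
\]
where $|\theta_1|,|\theta_2|\le12\eta$. We eliminate $y$ and obtain, in the notation \eqref{Lambda},
\begin{equation}\label{elim}
(1+u)^{k_2}=\Lambda\,x^Ne^\theta,\qquad|\theta|\le12\eta\,(j_2+k_2).
\end{equation}

Suppose that $N=0$. Then $j_2\le m^2$, so $|\theta/k_2|\le15m^2\eta$. The number $\gamma=(1+u)e^{-\theta/k_2}$ belongs to $\mathcal G$, and
\[
\big|\varepsilon-|\gamma-1|\big|\le|1+u-\gamma|\le\tfrac32\cdot2\,|\theta/k_2|\le45\,m^2\eta .
\]
This contradicts \eqref{eps}. Hence $N$ is a nonzero integer. Taking moduli in \eqref{elim}, we get $|Ns+\log|\Lambda||\le C_m$. Each quadruple therefore allows at most $C_m$ values of $\lfloor s\rfloor$, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic.th}]
Let $L=\lceil n^{1/4}\rceil$. By Proposition \ref{sep}, at most $m(n-1)$ zeros are of the first kind. By Proposition \ref{sheets}, at most $m^2(n-1)/L$ zeros have $d_a>L$. By Proposition \ref{second}, at most $C_mL^3\log n$ other elements of $\mathcal N$ remain. Hence
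\[
\#\mathcal N\le m(n-1)+C_mn^{3/4}\log n ,
\]
and we conclude by Proposition \ref{winding}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{S3}

A perturbation may destroy a zero at which $\det DF=0$, so the passage to a generic mapping needs some care. Reductions of this sort are customary in the subject, compare \cite{KS}. We prove the version that we need.

\begin{lemma}\label{perturb}
Let $m\ge2$. For every $F$ as in \eqref{F} there is $W\in\mathbb C$ such that $F-W=(p-W)-\overline q$ is generic and $Z(F-W)\ge Z(F)$.
\end{lemma}
\begin{proof}
We first check that $F-W$ is generic for almost every $W$. By Sard's theorem, condition (i) fails only for $W$ in a null set. If (ii) fails, then $z$ belongs to the finite set $q^{-1}(V)$ and
\[
W=p(z)-\overline{q(w)}=p(w)-\overline{q(z)} .
\]
Thus $p(w)+\overline{q(w)}=p(z)+\overline{q(z)}$. By \eqref{wil}, this leaves finitely many $w$, and hence finitely many $W$.

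Choose disjoint closed disks $D_a$ centered at the zeros $a$ of $F$, and let $\iota_a$ be the winding number of $F$ along $\partial D_a$. Take $r>0$, smaller than the minimum of $|F|$ on all the circles $\partial D_a$, such that $F-W$ is generic for almost every $W\in\partial B_r$. For these $W$, let $n_a(W)$ be the number of zeros of $F-W$ in $D_a$. The signs of $\det DF$ at these zeros have sum $\iota_a$. We claim that the mean value of $n_a$ over $\partial B_r$ is at least $1$.

This is clear if $\iota_a\ne0$. If $\iota_a=0$, then $n_a(W)$ is even, and it suffices to show that $F(D_a)$ contains half of $\partial B_r$. Let $\Omega\subset D_a$ be the component of $\{|F|<r\}$ which contains $a$. Since $|F|$ is subharmonic, $\Omega$ is simply connected, so $\partial\Omega$ is connected. Therefore $F(\partial\Omega)$ is a closed arc of $\partial B_r$, or the whole circle. By the maximum principle, its convex hull contains $F(a)=0$. So it contains a half circle, and the claim follows.

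Summing over $a$, we find $W\in\partial B_r$ with $F-W$ generic and $\sum_an_a(W)\ge Z(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $m=1$, the theorem of Khavinson and \'Swi\c atek \cite{KS} states that $Z(n,1)\le3n-2$. For $m\ge2$ we apply Theorem \ref{generic.th} to the mapping $F-W$ given by Lemma \ref{perturb}.
\end{proof}

\section{A lower bound}\label{S4}

We finally show that the slope in \eqref{bound} must grow linearly with $m$. The construction intersects two pencils of lines, as in Wilmshurst's example \cite{W}, and uses a small leading coefficient, as in Lundberg's probabilistic argument \cite{L}. It is elementary, and we claim no priority for it.

\begin{theorem}\label{lower}
For all $n>m\ge1$ we have $Z(n,m)\ge(m+1)n$.
\end{theorem}
\begin{proof}
Consider the lines $\ell_k=\{te^{i\pi k/n}:t\in\mathbb R\}$, $k=0,\dots,n-1$, and a point $z^*$ which lies on none of them. Let $Q(z)=e^{i\varphi}(z-z^*)^m$. The set $\{{\rm Re}\,Q=0\}$ consists of $m$ lines through $z^*$. We choose $\varphi$ so that none of these passes through $0$ or is parallel to one of the $\ell_k$. Then
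\[
R_k(t)=2\,{\rm Re}\,Q(te^{i\pi k/n})
\]
is a real polynomial of degree $m$, with $m$ simple nonzero real roots. Let $\beta_k$ be its leading coefficient.

For real $\sigma\ne0$ take $p=\sigma z^n+Q$ and $q=-Q$. Along $\ell_k$ the mapping $F$ is real, and equals
\[
(-1)^k\sigma t^n+R_k(t).
\]
For small $|\sigma|$ this polynomial has $m$ real roots near those of $R_k$. The substitution $t=|\sigma|^{-1/(n-m)}\xi$ shows that it has one further, large, real root for each real solution of
\[
(-1)^k\,{\rm sgn}(\sigma)\,\xi^{n-m}+\beta_k=0 .
\]
If $n-m$ is odd, there is one such solution for every $k$. If $n-m$ is even, then for every $k$ there are two solutions for one sign of $\sigma$ and none for the other. In both cases, a suitable sign gives at least $n$ large roots in total. All the zeros found are different from $0$, so they are distinct.
\end{proof}

Together, Theorems \ref{main} and \ref{lower} give
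\[
m+1\le\liminf_{n\to\infty}\frac{Z(n,m)}n\le\limsup_{n\to\infty}\frac{Z(n,m)}n\le2m+1 .
\]
For $m=1$ the upper value is attained \cite{G}. For $m\ge2$ we do not know the exact slope.

\end{document}
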